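\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[a4paper,top=2.5cm,bottom=2.5cm,left=2cm,right=2cm]{geometry}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\ptl}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\escpr}[1]{\langle#1\rangle}
\DeclareMathOperator{\divv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

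\begin{document}

\title[Euclidean regularity of subelliptic $p$-harmonic functions]{The Euclidean Lipschitz regularity of $p$-harmonic functions in the Heisenberg group and its failure in higher step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $1<p<\infty$, $p$-harmonic functions in the Heisenberg group $\hh^n$ have a locally bounded vertical derivative, and hence are locally Lipschitz in the Euclidean sense. The same holds for all degenerate equations of $p$-Laplace type built on H\"ormander vector fields of step two. A restriction on the step is necessary: for every $p\ne2$ and every $\alpha\in(0,1]$ we construct a $p$-harmonic function on a Carnot group which is not of Euclidean class $C^{0,\alpha}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of subelliptic $p$-harmonic functions in the directions that do not appear in their energy. Let $X=(X_1,\ldots,X_m)$ be smooth vector fields satisfying H\"ormander's condition on an open set $\Om\subseteq\rr^d$, and let $1<p<\infty$. A function is \emph{$p$-harmonic} if it locally minimizes $\int|Xu|^p\,dx$, that is, if it is a weak solution to
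\begin{equation}\label{eq:plap}
\sum_{i=1}^mX_i^*\big(|Xu|^{p-2}X_iu\big)=0.
\end{equation}
More generally we consider
\begin{equation}\label{eq:main}
\sum_{i=1}^mX_i^*\big(A_i(x,Xu)\big)=0,
\end{equation}
where $D_\xi A(x,\xi)$ is elliptic and of size $(\mu^2+|\xi|^2)^{(p-2)/2}$ for some $\mu\ge0$, see Definition \ref{def:structure}. The model case is the Heisenberg group $\hh^n$, where the only direction missing from $X$ is the vertical one, $T=\ptl_t$. When $p=2$, solutions to \eqref{eq:plap} are smooth in all directions by H\"ormander's theorem \cite{Hor}. When $p\ne2$ smoothness fails already in $\rr^2$, and the question is whether the equation still controls the first derivatives in the missing directions.

Our main result, Theorem \ref{th:main}, gives a positive answer for all $1<p<\infty$ and all $\mu\ge0$ when the vector fields have step two. Every weak solution to \eqref{eq:main} is then locally Lipschitz in the Euclidean sense, and its full gradient $Du$ satisfies
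\begin{equation}\label{eq:introest}
\|Du\|_{L^\infty(\Om')}^p\le C\int_{\Om''}(\mu^2+|Xu|^2)^{\frac p2}\,dx
\end{equation}
whenever $\Om'\Subset\Om''\Subset\Om$. In particular, $Tu$ is locally bounded for every $p$-harmonic function in $\hh^n$, with a sub-Riemannian or a smooth uniformly convex sub-Finsler norm. As a consequence, entire solutions of subquadratic growth do not depend on $t$ (Corollary \ref{cor:group}).

For general H\"ormander vector fields the answer is negative. In Theorem \ref{th:counter} we show that for every $p\ne2$ and every $\alpha\in(0,1]$ there is a $p$-harmonic function on an open subset of a Carnot group which is not locally $\alpha$-H\"older continuous in the Euclidean sense. For $p>7$, Lipschitz continuity already fails for a system of polynomial vector fields of step five in $\rr^5$.

The vertical derivative has been the central difficulty of the theory from the start, because it appears as soon as the equation is differentiated horizontally. H\"older continuity of solutions, with a small exponent, holds in any step by Capogna, Danielli and Garofalo \cite{CDG}. Capogna \cite{Cap97,Cap99} proved gradient regularity in Carnot groups for equations with quadratic growth. For \eqref{eq:plap} in $\hh^n$, Domokos \cite{Dom} proved that $Tu\in L^p_{loc}$ if $1<p<4$. After the work of Manfredi and Mingione \cite{MM}, the range $2\le p<4$ was treated by Mingione, Zatorska-Goldstein and Zhong \cite{MZZ}. They obtained H\"older continuity of $Du$ when $\mu>0$, while for $\mu=0$ they obtained $Xu\in L^\infty_{loc}$ and $Tu\in L^q_{loc}$ for all finite $q$. The restriction on $p$ was removed for the \emph{horizontal} gradient, which is bounded and H\"older continuous by Zhong \cite{Zho} and Mukherjee and Zhong \cite{MZ}, see also \cite{Ric} and the survey \cite{CCZ}. This theory was extended to contact manifolds in \cite{CCLO}, and to all vector fields of step two by Citti and Mukherjee \cite{CM}. These works get around the vertical derivative by means of bounds for the weighted integrals $\int(\mu^2+|Xu|^2)^{(p-2)/2}|Tu|^q$ with $q$ finite. To our knowledge, even in $\hh^1$, the boundedness of $Tu$ for solutions to \eqref{eq:plap} was open for every $p\ne2$, and for $p>4$ it was not known that $Tu\in L^p_{loc}$. The horizontal part of \eqref{eq:introest} is thus due to \cite{Zho,CM}, although our proof does not use it. What is new is the bound in the remaining directions.

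Our starting point is the method by which Giovannardi, Pinamonti, Pozuelo and Verzellesi \cite{GPPV}, following Cheng, Hwang and Yang \cite{CHY}, construct Euclidean Lipschitz $t$-graphs of constant sub-Finsler mean curvature in $\hh^n$. They extend the horizontal norm to all directions, regularize, and differentiate the resulting elliptic equation along the \emph{Euclidean} coordinates. Up to a correction, these derivatives solve the linearized equation. The maximum principle, which does not see the size of the ellipticity constant, then reduces the gradient bound to a barrier argument at the boundary.

We follow the same scheme, but an interior estimate requires a local maximum principle. This is delicate, since the linearized operator carries the weight $|Xu|^{p-2}$, which may vanish or blow up exactly where $|Du|$ is largest. The step two condition shows that this happens only on a thin set. More precisely, if $g$ and $w$ denote the regularized lengths of $Xu$ and $Du$, we prove in Proposition \ref{prop:gain} that
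\begin{equation}\label{eq:introgain}
\int_{B_\rho}\Big(\frac gw\Big)^{p-2-\theta}w^q\,dx\le\frac{Cq^2}{(r-\rho)^2}\int_{B_r}\Big(\frac gw\Big)^{p-2}w^q\,dx
\end{equation}
for all $q\ge p$, with $\theta>0$ independent of $q$. The Sobolev inequality improves the power of $w$ at the price of a higher power of $g/w$, and \eqref{eq:introgain} pays that price. Moser's iteration \cite{Mos} can therefore be run with respect to the fixed measure $(g/w)^{p-2}dx$. Test functions mixing horizontal derivatives with powers of the vertical one come from \cite{MZZ,Zho}. Negative powers of the gradient were used by Damascelli and Sciunzi \cite{DS} to control the critical set for the Euclidean equation $-\Delta_pu=f(u)$ with $f>0$. Here the commutators play the role of $f$.

The counterexamples rest on the opposite phenomenon. In higher step the weight can confine the linearized operator to very thin channels. Along such a channel, rapid oscillations in a direction of high degree travel from the boundary to the interior without being damped. We capture this with explicit barriers.

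Section \ref{sc:prel} fixes the notation and the class of equations. In Section \ref{sc:approx} we build the elliptic approximation, and Section \ref{sc:apriori} contains the \emph{a priori} estimates. Theorem \ref{th:main} and its consequences are proved in Section \ref{sc:main}, and the counterexamples are constructed in Section \ref{sc:counter}.

\section{Preliminaries}\label{sc:prel}

\subsection{Notation}
We write $D=(\ptl_1,\ldots,\ptl_d)$ for the Euclidean gradient and $B_r$ for concentric Euclidean balls. Lipschitz and H\"older continuity always refer to the Euclidean distance, or to local coordinates on a Lie group. Integrals are taken with respect to the Lebesgue or Haar measure, and $X_i^*=-X_i-\divv X_i$. We let $Xf=(X_if)_i$ and $XXf=(X_iX_jf)_{i,j}$. The space $W^{1,p}_X(\Om)$ consists of the functions $f\in L^p(\Om)$ with $Xf\in L^p(\Om,\rr^m)$, and $W^{1,p}_{X,0}(\Om)$ is the closure of $C_c^\infty(\Om)$ in it. By Friedrichs' lemma, the mollifications of $f\in W^{1,p}_{X,loc}(\Om)$ converge to $f$ in $W^{1,p}_{X,loc}(\Om)$, see \cite{GN}.

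\subsection{Vector fields of step two}\label{sub:step}
We say that $X$ has \emph{step at most $s$} if the $X_i$ and their commutators of length at most $s$ span $\rr^d$ at each point. Assume that $X$ has step at most two and let $B\Subset\Om$ be a ball. On $B$, each $\ptl_k$ is a combination with bounded coefficients of the fields $X_i$ and $[X_i,X_j]$. Hence there is $C_0$ such that
\begin{equation}\label{eq:step}
|Df|\le C_0\big(|Xf|+|XXf|\big)\qquad\text{in $B$, for all }f\in C^2(B).
\end{equation}
By H\"ormander's subelliptic estimate \cite{Hor} and the fractional Sobolev embedding there is $\chi>1$ such that, after enlarging $C_0$,
\begin{equation}\label{eq:sob}
\Big(\int_B|f|^{2\chi}\Big)^{\frac1\chi}\le C_0\int_B\big(|Xf|^2+f^2\big)\qquad\text{for all }f\in C_c^\infty(B).
\end{equation}
We call $B$ \emph{small} if its radius is at most $1$ and there are an index $i$ and a linear function $\ell$ with $X_i\ell\ge1$ on $B$. Every point is the center of arbitrarily small such balls. On a small ball $\divv(e^{M\ell}X_i)\ge e^{M\ell}$ for $M$ large. Multiplying by $|f|^p$ and integrating by parts we obtain
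\begin{equation}\label{eq:poinc}
\|f\|_{L^p(B)}\le C\|Xf\|_{L^p(B)}\qquad\text{for all }f\in W^{1,p}_{X,0}(B).
\end{equation}

\subsection{Carnot groups}
A Carnot group $\GG$ of step $s$ is a simply connected Lie group whose Lie algebra splits as $V_1\oplus\cdots\oplus V_s$, with $[V_1,V_i]=V_{i+1}$ and $V_{s+1}=\{0\}$. In this setting $X$ is a basis of $V_1$, viewed as left-invariant vector fields. We denote by $\delta_r$ the dilations and by $\cB(x,r)$ the Carnot--Carath\'eodory balls. If $s=2$, then $Tu$ is the vector of the derivatives of $u$ along a fixed basis of $V_2$. The Heisenberg group $\hh^n$ is $\rr^{2n+1}$ with the horizontal fields $\ptl_{x_i}+y_i\ptl_t$ and $\ptl_{y_i}-x_i\ptl_t$, and with $T=\ptl_t$.

\subsection{Equations of $p$-Laplace type}
\begin{definition}\label{def:structure}
Let $1<p<\infty$, $\mu\ge0$ and $\Lambda\ge1$. A continuous map $A:\Om\times\rr^m\to\rr^m$ is \emph{of type $(p,\mu,\Lambda)$} if $A(x,\cdot)$ is $C^1$ outside the origin and
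\begin{equation}\label{eq:structure}
\begin{gathered}
\escpr{D_\xi A(x,\xi)a,a}\ge\Lambda^{-1}(\mu^2+|\xi|^2)^{\frac{p-2}2}|a|^2,\qquad |D_\xi A(x,\xi)|\le\Lambda(\mu^2+|\xi|^2)^{\frac{p-2}2},\\
|A(x,\xi)|\le\Lambda(\mu^2+|\xi|^2)^{\frac{p-1}2},\qquad|A(x,\xi)-A(y,\xi)|\le\Lambda|x-y|(\mu^2+|\xi|^2)^{\frac{p-1}2}
\end{gathered}
\end{equation}
for all $x,y\in\Om$, $\xi\ne0$ and $a\in\rr^m$. A \emph{weak solution} to \eqref{eq:main} is a function $u\in W^{1,p}_{X,loc}(\Om)$ such that $\int\escpr{A(x,Xu),X\phi}=0$ for all $\phi\in C_c^\infty(\Om)$.
\end{definition}

Besides $A=|\xi|^{p-2}\xi$, the definition covers the sub-Finsler $p$-Laplacian $A=\frac1pD_\xi\|\xi\|_{K,*}^p$. Here $\|\cdot\|_{K,*}$ is the support function of a $C^2$ convex body $K$ with positive curvatures which contains $0$ in its interior. Integrating \eqref{eq:structure} along segments gives the usual inequalities
\begin{equation}\label{eq:monotone}
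\begin{gathered}
\escpr{A(x,\xi)-A(x,\xi'),\xi-\xi'}\ge c\,(\mu+|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\\
\escpr{A(x,\xi),\xi}\ge c\,|\xi|^p-C\mu^p,
\end{gathered}
\end{equation}
with $c,C>0$ depending only on $p$ and $\Lambda$.

\section{The elliptic approximation problem}\label{sc:approx}

Let $X$ have step at most two, let $A$ be of type $(p,\mu,\Lambda)$, and let $B\Subset\Om$ be a small ball. For $0<\eps<\min\{1,\operatorname{dist}(B,\ptl\Om)\}$ we set
\[
X^\eps=(X_1,\ldots,X_m,\eps\ptl_1,\ldots,\eps\ptl_d),\qquad\mu_\eps=(\mu^2+\eps^2)^{\frac12}.
\]
As in the Finsler approximation of \cite{GPPV} and the Riemannian one of \cite{CCLO}, we have to extend $A$ to the new directions without losing its structure.

\begin{lemma}\label{lm:ext}
There are smooth maps $A^\eps:\overline B\times\rr^{m+d}\to\rr^{m+d}$ of type $(p,\mu_\eps,\Lambda')$, with $\Lambda'=\Lambda'(p,\Lambda,m,d)$, such that $A^\eps(x,\xi_\eps,\zeta_\eps)\to(A(x,\xi),0)$ whenever $\eps\to0$, $\xi_\eps\to\xi$ in $\rr^m$ and $\zeta_\eps\to0$ in $\rr^d$.
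\end{lemma}

\begin{proof}
Let $\lambda=(2p\Lambda)^{-1}$. Then $A'=A-\lambda(\mu^2+|\xi|^2)^{(p-2)/2}\xi$ is of type $(p,\mu,2\Lambda)$. For $K\ge1$ put
\[
\tau=(\eps^2+|\zeta|^2)^{\frac12},\qquad G_K=(\mu_\eps^2+|\xi|^2+K^2|\zeta|^2)^{\frac12},\qquad G=G_1=(\mu^2+|\xi|^2+\tau^2)^{\frac12}.
\]
With standard mollifiers $\varrho_d$ and $\varrho_m$ on $\rr^d$ and $\rr^m$, define the smooth maps
\begin{align*}
A'_\eps(x,\xi,\zeta)&=\iint A'(x+\eps y,\xi+\tau z)\varrho_d(y)\varrho_m(z)\,dy\,dz,\\
A^\eps(x,\xi,\zeta)&=\big(A'_\eps(x,\xi,\zeta),0\big)+\lambda G_K^{p-2}(\xi,K^2\zeta).
\end{align*}
The convergence statement follows from the continuity of $A'$.

For $s>-1$, the integral $\int(\mu^2+|\xi+\tau z|^2)^{s/2}\varrho_m(z)\,dz$ is a positive, continuous and $s$-homogeneous function of $(\mu,\xi,\tau)\ne0$, so it is comparable to $G^s$. We use this with $s=p-2$ and $s=p-1$. Since $|D_\zeta\tau|\le1$, we get
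\[
\escpr{D_\xi A'_\eps\,a,a}\ge cG^{p-2}|a|^2,\qquad|D_\xi A'_\eps|+|D_\zeta A'_\eps|\le CG^{p-2},\qquad|A'_\eps|+|D_xA'_\eps|\le CG^{p-1},
\]
with $c$ and $C$ independent of $\eps$, $\mu$ and $K$. The second summand of $A^\eps$ is the gradient of $\lambda G_K^p/p$. Its Hessian at a vector $(a,b)\in\rr^m\times\rr^d$ is at least $\lambda\min\{1,p-1\}G_K^{p-2}K^2|b|^2$. As $G\le G_K\le KG$, it follows that
\[
\escpr{D_{(\xi,\zeta)}A^\eps\,(a,b),(a,b)}\ge G^{p-2}\Big(c|a|^2-C|a||b|+\lambda\min\{1,p-1\}K^{\min\{p,2\}}|b|^2\Big).
\]
We fix $K$ so large that the last quadratic form is positive definite. The upper bounds in \eqref{eq:structure} are then immediate.
\end{proof}

\begin{proposition}\label{prop:approx}
Let $u$ be a weak solution to \eqref{eq:main} in $\Om$. There are a sequence $\eps\to0$ and solutions $u_\eps\in C^\infty(B)$ to
\begin{equation}\label{eq:approx}
\sum_{i=1}^{m+d}(X_i^\eps)^*\big(A_i^\eps(x,X^\eps u_\eps)\big)=0
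\end{equation}
such that $u_\eps\to u$ in $L^p(B)$ and $X^\eps u_\eps\to(Xu,0)$ in $L^p(B,\rr^{m+d})$.
\end{proposition}

\begin{proof}
Take a sequence in $C^\infty(\overline B)$ converging to $u$ in $W^{1,p}_X(B)$. We label it $v_\eps$, where the sequence $\eps\to0$ is chosen so that $\eps\sup_B|Dv_\eps|\to0$. Thus $X^\eps v_\eps\to(Xu,0)$ in $L^p$. By Lemma \ref{lm:ext} and dominated convergence, along a subsequence,
\begin{equation}\label{eq:fluxconv}
A^\eps(x,X^\eps v_\eps)\to(A(x,Xu),0)\qquad\text{in }L^{p/(p-1)}(B).
\end{equation}

For fixed $\eps$, the quantities $|X^\eps f|$ and $|Df|$ are comparable and $\mu_\eps>0$. Hence \eqref{eq:approx} is a non-degenerate Euclidean equation in divergence form, with smooth coefficients and standard $p$-growth. By the theory of monotone operators it has a solution $u_\eps\in v_\eps+W^{1,p}_0(B)$. This solution is locally $C^{1,\alpha}$ by \cite{LU,Tol}, and hence smooth by Schauder theory.

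Let $f_\eps=u_\eps-v_\eps$. Testing \eqref{eq:approx} with $f_\eps$ and using the second inequality in \eqref{eq:monotone} for $A^\eps$, we see that $X^\eps u_\eps$ is bounded in $L^p(B)$. The function $f_\eps$ is also admissible in \eqref{eq:main}, so
\[
\int_B\escpr{A^\eps(x,X^\eps u_\eps)-A^\eps(x,X^\eps v_\eps),X^\eps f_\eps}=\int_B\escpr{(A(x,Xu),0)-A^\eps(x,X^\eps v_\eps),X^\eps f_\eps}.
\]
The right-hand side tends to $0$ by \eqref{eq:fluxconv}. The first inequality in \eqref{eq:monotone}, together with H\"older's inequality if $p<2$, gives $X^\eps f_\eps\to0$ in $L^p$. Finally $f_\eps\to0$ in $L^p$ by \eqref{eq:poinc}.
\end{proof}

\section{A priori estimates for the Euclidean gradient}\label{sc:apriori}

In this section $B=B_R$ with $R\le1$, and $X$ is any family of smooth vector fields on $\overline B$ satisfying \eqref{eq:step} and \eqref{eq:sob}. We assume that $A$ is smooth and of type $(p,\mu,\Lambda)$ with $\mu>0$, and that $u\in C^\infty(B)$ solves \eqref{eq:main}. Constants depend only on $d$, $m$, $p$, $\Lambda$, $R$, $C_0$, $\chi$ and an upper bound for the $C^2(\overline B)$ norms of the coefficients of $X$. In particular they do not depend on $\mu$, nor on the exponents $\beta$ and $q$ below. Repeated indices are summed.

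We set
\[
g=(\mu^2+|Xu|^2)^{\frac12},\qquad w=(\mu^2+|Du|^2)^{\frac12},\qquad H=|XXu|,\qquad S=\Big(\sum_{j,k}(\ptl_kX_ju)^2\Big)^{\frac12}.
\]
Both $g$ and $w$ are smooth and positive. The functions $e_{jk}=\ptl_kX_ju-X_j\ptl_ku$ satisfy $|e_{jk}|\le Cw$. Hence
\begin{equation}\label{eq:basic}
g\le Cw,\qquad|Xg|\le H\le CS,\qquad|Xw|\le|XDu|\le S+Cw,
\end{equation}
while the step two condition \eqref{eq:step} gives
\begin{equation}\label{eq:wH}
w\le C(g+H).
\end{equation}
We also write $\cA_i=A_i(x,Xu)$ and $a_{ij}=\ptl_{\xi_j}A_i(x,Xu)$. For any vector field $Y$ the chain rule and \eqref{eq:structure} give
\begin{equation}\label{eq:chain}
|\cA_i|\le\Lambda g^{p-1},\qquad|Y\cA_i-a_{ij}YX_ju|\le C|Y|g^{p-1}.
\end{equation}

\begin{lemma}\label{lm:diff}
Let $Z$ be one of the fields $\ptl_1,\ldots,\ptl_d,X_1,\ldots,X_m$. Then, for all $\phi\in C_c^\infty(B)$,
\begin{equation}\label{eq:diff}
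\Big|\int a_{ij}\,ZX_ju\,X_i\phi\Big|\le C\int g^{p-1}|X\phi|+C\int g^{p-2}(S+g)|\phi|.
\end{equation}
\end{lemma}

\begin{proof}
We test \eqref{eq:main} with $Z\phi$, write $X_iZ\phi=ZX_i\phi+[X_i,Z]\phi$ and integrate by parts in both terms. This yields
\[
\int\big(Z\cA_i+\cA_i\divv Z\big)X_i\phi+\int\big([X_i,Z]\cA_i+\cA_i\divv[X_i,Z]\big)\phi=0.
\]
The conclusion follows from \eqref{eq:chain} with $Y=Z$ and $Y=[X_i,Z]$.
\end{proof}

We first differentiate in the Euclidean directions. The resulting inequality is the localized counterpart of the maximum principle for the gradient in \cite[Section 4]{GPPV}.

\begin{proposition}\label{prop:cacc}
For all $\beta\ge0$ and all non-negative $\eta\in C_c^\infty(B)$,
\begin{equation}\label{eq:cacc}
\int\eta^2g^{p-2}w^\beta(S+w)^2\le C(\beta+1)\int(\eta^2+|D\eta|^2)g^{p-2}w^{\beta+2}.
\end{equation}
\end{proposition}

\begin{proof}
We use \eqref{eq:diff} with $Z=\ptl_k$ and $\phi_k=\eta^2w^\beta\ptl_ku$, and sum over $k$. Since $\ptl_ku\,X_j\ptl_ku=wX_jw$,
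\begin{align*}
a_{ij}\,\ptl_kX_ju\,X_i\phi_k
&=\eta^2w^\beta a_{ij}\,\ptl_kX_ju\,(\ptl_kX_iu-e_{ik})+\beta\eta^2w^{\beta-1}a_{ij}(wX_jw+e_{jk}\ptl_ku)X_iw\\
&\quad+2\eta w^\beta a_{ij}\,\ptl_kX_ju\,\ptl_ku\,X_i\eta\\
&\ge g^{p-2}w^\beta\Big(\Lambda^{-1}\eta^2\big(S^2+\beta|Xw|^2\big)-C\eta^2w\big(S+\beta|Xw|\big)-C\eta|D\eta|wS\Big).
\end{align*}
By \eqref{eq:basic}, the integrands on the right-hand side of \eqref{eq:diff} are at most
\[
Cg^{p-2}w^{\beta+1}\Big(\eta^2\big(S+w+\beta|Xw|\big)+\eta|D\eta|w\Big).
\]
Young's inequality allows us to absorb all the terms that are linear in $S$ or in $|Xw|$. This bounds $\int\eta^2g^{p-2}w^\beta S^2$ by the right-hand side of \eqref{eq:cacc}, and \eqref{eq:cacc} follows.
\end{proof}

Next we differentiate in the horizontal directions. This is the only place where \eqref{eq:wH} is used.

\begin{proposition}\label{prop:gain}
There is a constant $\theta\in(0,\frac12]$ such that, for all $\beta\ge0$ and all non-negative $\eta\in C_c^\infty(B)$,
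\begin{equation}\label{eq:gain}
\int\eta^2\Big(\frac wg\Big)^\theta g^{p-2}w^{\beta+2}\le C(\beta+1)^2\int(\eta^2+|D\eta|^2)g^{p-2}w^{\beta+2}.
\end{equation}
\end{proposition}

\begin{proof}
We claim that every non-negative $\psi\in C_c^\infty(B)$ satisfies
\begin{equation}\label{eq:hardy}
\int g^{p-2}H^2\psi\le C_1\int g^{p-1}\Big((H+w)|X\psi|+(S+w)\psi\Big).
\end{equation}
To see this, we use \eqref{eq:diff} with $Z=X_l$ and $\phi_l=\psi X_lu$, and sum over $l$. We have $|\phi_l|\le g\psi$ and $|X\phi_l|\le H\psi+g|X\psi|$. So by \eqref{eq:basic} the right-hand side of \eqref{eq:diff} is controlled by that of \eqref{eq:hardy}. On the left-hand side,
\[
a_{ij}\,X_lX_ju\,X_i\phi_l=\psi\,a_{ij}\,X_lX_ju\,X_lX_iu+\psi\,a_{ij}\,X_lX_ju\,[X_i,X_l]u+a_{ij}\,X_lX_ju\,X_lu\,X_i\psi.
\]
The first term is at least $\Lambda^{-1}g^{p-2}H^2\psi$, and the third is bounded in absolute value by $Cg^{p-1}H|X\psi|$. For the second, put $t_{il}=[X_i,X_l]u$, so that $|t_{il}|\le Cw$ and $|Xt_{il}|\le C(S+w)$. By \eqref{eq:chain} and an integration by parts,
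\[
\Big|\int\psi\,a_{ij}\,X_lX_ju\;t_{il}\Big|\le\Big|\int\cA_i\,X_l^*(\psi t_{il})\Big|+C\int g^{p-1}w\psi\le C\int g^{p-1}\big(w|X\psi|+(S+w)\psi\big).
\]
This proves \eqref{eq:hardy}.

Now let $0<\theta\le\frac12$ and $\psi=\eta^2w^{\beta+\theta}g^{-\theta}$. By \eqref{eq:basic},
\begin{equation}\label{eq:Xpsi}
|X\psi|\le\theta\,\frac Hg\,\psi+C\Big(\frac wg\Big)^\theta w^{\beta-1}\Big((\beta+1)\eta^2(S+w)+\eta|D\eta|w\Big).
\end{equation}
By \eqref{eq:wH}, the first summand contributes to the right-hand side of \eqref{eq:hardy} at most
\[
C_1\theta\int g^{p-2}(H+w)H\psi\le C_2\theta\int g^{p-2}(H^2+g^2)\psi,
\]
where $C_2$ depends neither on $\theta$ nor on $\beta$. We fix $\theta=\min\{\frac12,\frac1{2C_2}\}$ and absorb the term with $H^2$ in the left-hand side.

Each of the remaining terms, as well as $g^p\psi$, contains the factor
\[
g^{p-1}\Big(\frac wg\Big)^\theta=g^{p-2}w\Big(\frac gw\Big)^{1-\theta}\le Cg^{p-2}w.
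\]
Since $g+H+w\le C(S+w)$, we arrive at
\[
\int g^{p-2}(H^2+g^2)\psi\le C\int g^{p-2}w^\beta\Big((\beta+1)\eta^2(S+w)^2+\eta|D\eta|w(S+w)\Big).
\]
By \eqref{eq:wH}, the left-hand side controls the left-hand side of \eqref{eq:gain}. By Young's inequality and Proposition \ref{prop:cacc}, the right-hand side is controlled by the right-hand side of \eqref{eq:gain}.
\end{proof}

\begin{proposition}\label{prop:sup}
It holds that
\[
\sup_{B_{R/2}}w^p\le C\int_{B_R}g^p.
\]
\end{proposition}

\begin{proof}
For $\sigma\in\rr$, $q\ge p$ and $r<R$ define the finite quantities
\[
J_\sigma(q,r)=\int_{B_r}\Big(\frac gw\Big)^\sigma w^q.
\]
Let $\rho<r<R$, and let $\eta\in C_c^\infty(B_r)$ satisfy $0\le\eta\le1$, $\eta=1$ on $B_\rho$ and $|D\eta|\le2/(r-\rho)$. We take $\beta=q-p$, so that $g^{p-2}w^{\beta+2}=(g/w)^{p-2}w^q$. Proposition \ref{prop:gain} gives
\begin{equation}\label{eq:J1}
J_{p-2-\theta}(q,\rho)\le\frac{Cq^2}{(r-\rho)^2}J_{p-2}(q,r).
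\end{equation}
By \eqref{eq:basic}, the function $f=\eta g^{p/2}w^{\beta/2}$ satisfies
\[
|Xf|+|f|\le Cg^{\frac{p-2}2}w^{\frac\beta2}\Big((\beta+1)\eta(S+w)+|D\eta|w\Big).
\]
Hence \eqref{eq:sob} and Proposition \ref{prop:cacc} give
\begin{equation}\label{eq:J2}
J_{p\chi}(\chi q,\rho)^{\frac1\chi}\le\frac{Cq^3}{(r-\rho)^2}J_{p-2}(q,r).
\end{equation}
Let
\[
\tau=\frac{\theta}{p\chi-p+2+\theta}\in(0,1),\qquad\kappa=1-\tau+\tau\chi>1.
\]
Then $(1-\tau)(p-2-\theta)+\tau p\chi=p-2$. By H\"older's inequality, \eqref{eq:J1} and \eqref{eq:J2},
\[
J_{p-2}(\kappa q,\rho)\le J_{p-2-\theta}(q,\rho)^{1-\tau}J_{p\chi}(\chi q,\rho)^\tau\le\Big(\frac{Cq^3}{(r-\rho)^2}J_{p-2}(q,r)\Big)^\kappa.
\]
With $q_i=\kappa^ip$ and $r_i=R/2+2^{-i}R/4$, this reads
\[
J_{p-2}(q_{i+1},r_{i+1})^{1/q_{i+1}}\le\big(C4^i\kappa^{3i}\big)^{1/q_i}J_{p-2}(q_i,r_i)^{1/q_i}.
\]
The product of the factors converges. The measure $(g/w)^{p-2}dx$ has a positive continuous density, so its $L^q$ norms on $B_{R/2}$ tend to the supremum norm. Therefore
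\begin{equation}\label{eq:moser}
\sup_{B_{R/2}}w^p\le CJ_{p-2}(p,3R/4).
\end{equation}

It remains to estimate the last integral. Note that $J_p(p,\rho)=\int_{B_\rho}g^p$. By H\"older's inequality, \eqref{eq:J1} and Young's inequality,
\[
J_{p-2}(p,\rho)\le J_{p-2-\theta}(p,\rho)^{\frac2{2+\theta}}J_p(p,\rho)^{\frac\theta{2+\theta}}\le\frac12J_{p-2}(p,r)+\frac C{(r-\rho)^{4/\theta}}\int_{B_R}g^p
\]
for $3R/4\le\rho<r\le7R/8$. Since $J_{p-2}(p,\cdot)$ is bounded on this interval, the standard iteration lemma \cite[Lemma 6.1]{Giu} gives $J_{p-2}(p,3R/4)\le C\int_{B_R}g^p$. Together with \eqref{eq:moser}, this ends the proof.
\end{proof}

\section{Euclidean Lipschitz regularity in step two}\label{sc:main}

The estimates above are uniform along the approximation of Section \ref{sc:approx}, so they pass to weak solutions.

\begin{theorem}\label{th:main}
Let $X_1,\ldots,X_m$ be smooth vector fields of step at most two on an open set $\Om\subseteq\rr^d$. Let $1<p<\infty$ and $\mu\ge0$, and let $A$ be of type $(p,\mu,\Lambda)$. Then every weak solution $u\in W^{1,p}_{X,loc}(\Om)$ to \eqref{eq:main} has a representative which is locally Lipschitz for the Euclidean distance. Moreover, for all open sets $\Om'\Subset\Om''\Subset\Om$,
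\[
\|Du\|_{L^\infty(\Om')}^p\le C\int_{\Om''}(\mu^2+|Xu|^2)^{\frac p2},
\]
where $C$ depends only on $p$, $\Lambda$, $X$, $\Om'$ and $\Om''$.
\end{theorem}

\begin{proof}
Let $B_R\Subset\Om''$ be a small ball and let $u_\eps$ be given by Proposition \ref{prop:approx}. The family $X^\eps$ contains $X$, so it satisfies \eqref{eq:step} and \eqref{eq:sob} with the same $C_0$ and $\chi$. Its coefficients are bounded in $C^2(\overline{B_R})$ uniformly in $\eps$, and $A^\eps$ is smooth and of type $(p,\mu_\eps,\Lambda')$. Thus Proposition \ref{prop:sup} gives
\[
\sup_{B_{R/2}}|Du_\eps|^p\le C\int_{B_R}(\mu_\eps^2+|X^\eps u_\eps|^2)^{\frac p2}
\]
with $C$ independent of $\eps$. As $\eps\to0$ we have $u_\eps\to u$ in $L^p(B_R)$, and the integral converges to $\int_{B_R}(\mu^2+|Xu|^2)^{p/2}$. Hence $Du\in L^\infty(B_{R/2})$, with the corresponding bound. Finitely many balls $B_{R/2}$ cover $\overline{\Om'}$, and the theorem follows.
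\end{proof}

On a group the estimate takes a scale-invariant form, which yields a Liouville theorem.

\begin{corollary}\label{cor:group}
Let $\GG$ be a Carnot group of step two, for instance $\hh^n$. Let $A=A(\xi)$ be of type $(p,\mu,\Lambda)$ and let $u$ be a weak solution to \eqref{eq:main} in $\Om\subseteq\GG$. If $\cB(x_0,2r)\Subset\Om$, then
\begin{equation}\label{eq:Tu}
\|Tu\|_{L^\infty(\cB(x_0,r))}\le\frac Cr\bigg(\frac1{|\cB(x_0,2r)|}\int_{\cB(x_0,2r)}(\mu^2+|Xu|^2)^{\frac p2}\bigg)^{\frac1p},
\end{equation}
where $C=C(\GG,p,\Lambda)$. If $\Om=\GG$ and $\sup_{\cB(0,r)}|u|=o(r^2)$ as $r\to\infty$, then $Tu=0$.
\end{corollary}

\begin{proof}
The function $x\mapsto r^{-1}u(x_0\,\delta_rx)$ solves the same equation. Theorem \ref{th:main}, applied to it with $\Om'=\cB(0,1)$ and $\Om''=\cB(0,2)$, gives \eqref{eq:Tu}.

Let $\Om=\GG$. Take a cutoff function $\eta$ supported in $\cB(0,3r)$, equal to $1$ on $\cB(0,2r)$, and with $|X\eta|\le C/r$. Testing the equation with $\eta^pu$ and using \eqref{eq:monotone} and \eqref{eq:Tu}, we get
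\[
\|Tu\|_{L^\infty(\cB(0,r))}\le C\Big(\frac\mu r+\frac1{r^2}\sup_{\cB(0,3r)}|u|\Big).
\]
The right-hand side tends to $0$ as $r\to\infty$.
\end{proof}

\begin{remark}
The growth condition is optimal. The function $u=t$ grows quadratically in $\hh^n$ and is $p$-harmonic for every $p$, because $|(x,y)|^{p-2}(y,-x)$ is divergence free.
\end{remark}

\section{Failure of Euclidean regularity in higher step}\label{sc:counter}

Let $p\ne2$ and let $\vs\in\{-1,1\}$ be the sign of $p-2$. We fix integers $h,k\ge1$ and a real number $j>1$, and we set $\omega=1$ if $p>2$ and $\omega=1-1/j$ if $p<2$. We assume that
\begin{equation}\label{eq:param}
\gamma:=h|p-2|>j+1,\qquad N_0:=2h+1+\frac{2h+2}j<k\omega.
\end{equation}
On $\rr^5$, with coordinates $(x,s,y,z,t)$, let $E=z^2-\vs x^2$ and $P=E^h$, and consider
\begin{equation}\label{eq:fields}
X_1=\ptl_x,\qquad X_2=\ptl_s,\qquad X_3=x^k\ptl_y,\qquad X_4=x^k\ptl_z,\qquad X_5=P\,\ptl_t.
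\end{equation}
These fields are divergence free. Taking commutators with $X_1$ we see that they have step at most $\max\{k,2h\}+1$.

Let $X'=(X_1,\ldots,X_4)$, acting on $\rr^4$. If $v=v(x,s,y,z)$ is a weak solution to
\begin{equation}\label{eq:reduced}
\mathcal Lv:=\sum_{i=1}^4X_i\Big(\big(P^2+|X'v|^2\big)^{\frac{p-2}2}X_iv\Big)=0,
\end{equation}
then $u=t+v$ is $p$-harmonic. Indeed, $Xu=(X'v,P)$ does not depend on $t$, so the fifth term in \eqref{eq:plap} vanishes. Let $Q=(-1,1)^4$ and $Q_+=Q\cap\{y>0\}$. We construct subsolutions in $Q_+$ whose height is much larger than their distance from $\{y=0\}$.

\begin{lemma}\label{lm:barrier}
Let $N>N_0$ and $0<l<k\omega$. For every sufficiently small $\rho>0$ there is a Lipschitz function $\varphi_\rho\ge0$ on $Q_+$ with the following properties.
\begin{enumerate}
\item[(i)] $\varphi_\rho$ vanishes outside $\{\rho<z<5\rho,\ \rho^l<y<5\rho^l\}$.
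\item[(ii)] $\varphi_\rho+|X'\varphi_\rho|\le C\rho$, and $\varphi_\rho(0,0,3\rho^l,3\rho)\ge\rho^N/2$.
\item[(iii)] $\mathcal L\varphi_\rho\ge0$ weakly in $Q_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The profile.} Let $e(\xi)=1-\vs\xi^2$, and let $F(\xi)=e(\xi)^{-\vs j}$ on the interval $I=\{e>0\}$. Then
\[
\frac{\xi F'}{e}=2j\,\xi^2\,e(\xi)^{-\vs j-2}\ge0,\qquad F''=2j\big(e(\xi)+2(j+\vs)\xi^2\big)e(\xi)^{-\vs j-2}>0.
\]
By \eqref{eq:param} there is $\vartheta\in(0,1)$ with $(1+\vartheta)(j+1)<(1-\vartheta)\gamma$. The function
\[
\Psi=(1+\vartheta)F''-2(1-\vartheta)\gamma\,\frac{\xi F'}e
\]
is then negative near the ends of $I$, that is, as $|\xi|\to1$ if $\vs=1$ and as $|\xi|\to\infty$ if $\vs=-1$. So it is bounded above, and we fix $c_0\in(0,1]$ such that $c_0\Psi\le1$ on $I$.

On $\{z>0,\ E>0\}$ define
\[
f=c_0z^2F(x/z)=c_0z^{2+2\vs j}E^{-\vs j},\qquad b=1+3s^2-f-\frac{(z-3\rho)^2}{\rho^2}-\frac{(y-3\rho^l)^2}{\rho^{2l}}.
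\]
Let $O=\{|s|<1,\ z>0,\ E>0,\ b>0\}$. We set $\varphi_\rho=\rho^Nb$ on $O$ and $\varphi_\rho=0$ elsewhere.

\emph{Size estimates.} From now on constants are independent of $\rho$, and $o(\cdot)$ refers to $\rho\to0$, uniformly on $O$. On $O$ we have $f<4$, $\rho<z<5\rho$ and $\rho^l<y<5\rho^l$, which gives (i).

If $\vs=1$, then $|x|<z$, and $f<4$ gives $e(x/z)\ge c\rho^{2/j}$. If $\vs=-1$, then $E\ge z^2$ and $|DE|=2\sqrt E$, and $f<4$ gives $x^2\le z^2e(x/z)\le C\rho^{2-2/j}$. In both cases
\begin{equation}\label{eq:size}
|x|\le C\rho^\omega,\qquad E\ge c\rho^{2+\frac2j},\qquad|D\log E|\le C\rho^{-1-\frac2j}\qquad\text{on }O.
\end{equation}
In particular $O\subseteq Q_+$ for small $\rho$, and $\overline O$ is a compact subset of $\{z>0,\ E>0\}$. Thus $b$ is smooth near $\overline O$ and vanishes on $\ptl O\cap Q_+$, so $\varphi_\rho$ is Lipschitz in $Q_+$. Differentiating $\log f$ and using $f<4$ and \eqref{eq:size}, we obtain
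\[
|Df|\le C\rho^{-1-\frac2j},\qquad|D^2f|\le C\rho^{-2-\frac4j}.
\]
Recall that $k\omega>l$, that $k\omega>N_0\ge3+4/j$ and that $\omega\le1$. It follows that
\begin{equation}\label{eq:bder}
\begin{gathered}
|X_1b|\le C\rho^{-1-\frac2j},\qquad|X_2b|+|X_3b|+|X_4b|\le C,\\
|X_3^2b|+|X_4^2b|+|X_4\log P|\,|X_4b|\le C\rho^{2(k\omega-l)}+C\rho^{2k\omega-2-\frac4j}=o(1),\\
|X_iX_nb|\le C\rho^{(k-1)\omega-l}+C\rho^{(k-1)\omega-1-\frac2j}+C\rho^{k\omega-2-\frac4j}\le C\rho^{-1}\qquad\text{for }i\ne n.
\end{gathered}
\end{equation}
The first line and the identity $b(0,0,3\rho^l,3\rho)=1-9c_0\rho^2$ give (ii). Moreover, \eqref{eq:size} yields $\rho^N/P\le C\rho^{N-N_0}\rho^{1+2/j}$, and therefore
\begin{equation}\label{eq:small}
\frac{|X_1\varphi_\rho|}P=o(1),\qquad\frac{|X_i\varphi_\rho|}P=o(\rho)\quad\text{for }i=2,3,4.
\end{equation}

\emph{The differential inequality.} Let $W=(P^2+|X'\varphi_\rho|^2)^{1/2}$, which is positive on $O$. There we have
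\[
\frac{\mathcal L\varphi_\rho}{\rho^NW^{p-2}}=\sum_{i,n=1}^4\Big(\delta_{in}+(p-2)\frac{X_i\varphi_\rho\,X_n\varphi_\rho}{W^2}\Big)X_iX_nb+(p-2)\frac{P^2}{W^2}\escpr{X'\log P,X'b}.
\]
By \eqref{eq:small}, the diagonal coefficients and $P^2/W^2$ are $1+o(1)$, while the off-diagonal coefficients are $o(\rho)$. By \eqref{eq:bder}, all terms are then $o(1)$, except for those containing
\[
X_2^2b=6,\qquad X_1^2b=-c_0F''(\xi),\qquad(p-2)\,X_1\log P\;X_1b=2c_0\gamma\,\frac{\xi F'(\xi)}{e(\xi)},
\]
where $\xi=x/z$. Since $F''$ and $\xi F'/e$ are non-negative, for small $\rho$ we obtain
\[
\frac{\mathcal L\varphi_\rho}{\rho^NW^{p-2}}\ge6-c_0\Psi(\xi)-o(1)>0\qquad\text{on }O.
\]

Finally, let $\zeta\in C_c^\infty(Q_+)$ be non-negative and let $\delta>0$. We multiply $\mathcal L\varphi_\rho\ge0$ by the Lipschitz function $\zeta\min\{\varphi_\rho/\delta,1\}$, which vanishes on $\ptl O$, and integrate by parts on $O$. The term in which the minimum is differentiated is non-negative, so
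\[
\int_O\min\{\varphi_\rho/\delta,1\}\,W^{p-2}\escpr{X'\varphi_\rho,X'\zeta}\le0.
\]
Letting $\delta\to0$ proves (iii), since $X'\varphi_\rho=0$ almost everywhere outside $O$.
\end{proof}

\begin{proposition}\label{prop:example}
Assume \eqref{eq:param} and let $N_0/(k\omega)<\alpha\le1$. Then there is a function on $Q\times\rr$ which is $p$-harmonic for the fields \eqref{eq:fields} and has no $C^{0,\alpha}$ representative in any neighborhood of the origin.
\end{proposition}

\begin{proof}
Choose $N>N_0$ and $l<k\omega$ with $N<\alpha l$. Let $\rho_i=5^{-i}$ and $\varphi=\sum_{i\ge i_0}\varphi_{\rho_i}$, with $i_0$ large. By Lemma \ref{lm:barrier}, the series converges uniformly and in $W^{1,p}_{X'}(Q_+)$, and the sets $\{\varphi_{\rho_i}>0\}$ are disjoint. The flux in \eqref{eq:reduced} vanishes where the gradient does, so the flux of $\varphi$ is the sum of the fluxes of the $\varphi_{\rho_i}$. Hence $\mathcal L\varphi\ge0$ weakly in $Q_+$.

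Since $X_1=\ptl_x$, the Poincar\'e inequality holds in $W^{1,p}_{X',0}(Q_+)$. Thus the functional $\int_{Q_+}(P^2+|X'v|^2)^{p/2}$, whose integrand is strictly convex in $X'v$, has a minimizer $v\in\varphi+W^{1,p}_{X',0}(Q_+)$. It satisfies $\mathcal Lv=0$. We test this equation and the inequality $\mathcal L\varphi\ge0$ with $(\varphi-v)^+$ and subtract. Strict monotonicity gives $X'(\varphi-v)^+=0$, and so
\begin{equation}\label{eq:compare}
v\ge\varphi\qquad\text{almost everywhere in }Q_+.
\end{equation}

Extend $v$ to $Q$ as an odd function of $y$. The extension lies in $W^{1,p}_{X'}(Q)$, because $v$ is a limit in $W^{1,p}_{X'}(Q_+)$ of Lipschitz functions vanishing near $\{y=0\}$. It solves \eqref{eq:reduced} in $Q$. Indeed, for a test function which is even in $y$, the integrand of the weak formulation is odd in $y$. For an odd test function the integrand is even, and the restriction of the test function to $Q_+$ belongs to $W^{1,p}_0(Q_+)\subseteq W^{1,p}_{X',0}(Q_+)$. Therefore $u=t+v$ is $p$-harmonic in $Q\times\rr$.

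Suppose that $u$ has a $C^{0,\alpha}$ representative near the origin. Then so does $v$. This representative vanishes on $\{y=0\}$ and satisfies \eqref{eq:compare} at every point of $Q_+$ near the origin. For large $i$ we get
\[
\tfrac12\rho_i^N\le v(0,0,3\rho_i^l,3\rho_i)-v(0,0,0,3\rho_i)\le C\rho_i^{\alpha l},
\]
which contradicts $N<\alpha l$.
\end{proof}

\begin{theorem}\label{th:counter}
Let $1<p<\infty$, $p\ne2$.
\begin{enumerate}
\item[(i)] For every $\alpha\in(0,1]$ there are a Carnot group $\GG$ and a $p$-harmonic function on a neighborhood of its identity which has no $C^{0,\alpha}$ representative near the identity.
\item[(ii)] If $p>7$, the fields $\ptl_x$, $\ptl_s$, $x^4\ptl_y$, $x^4\ptl_z$, $(z^2-x^2)\ptl_t$, which have step five, admit a $p$-harmonic function that is not locally Lipschitz.
\end{enumerate}
\end{theorem}

\begin{proof}
For (ii) take $h=1$, $k=4$ and $4<j<p-3$. Then \eqref{eq:param} holds, and Proposition \ref{prop:example} applies with $\alpha=1$.

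For (i) take $j=2$, an integer $h>3/|p-2|$, and $k$ so large that $N_0<\alpha k\omega$. Let $u$ be given by Proposition \ref{prop:example}. We lift it to a group. Assign weight $1$ to $x$ and $s$, weight $k+1$ to $y$ and $z$, and weight $\nu=2h(k+1)+1$ to $t$. Each $X_i$ lowers the weighted degree of polynomials by at least one. Hence all commutators of length larger than $\nu$ vanish. Moreover, all fields in the Lie algebra generated by the $X_i$ are triangular, and so complete.

Let $\GG$ be the free Carnot group of step $\nu$ with generators $Y_1,\ldots,Y_5$. By the Lie--Palais theorem \cite{Pal}, the Lie algebra homomorphism $Y_i\mapsto X_i$ integrates to a right action of $\GG$ on $\rr^5$. The orbit map $\pi:\GG\to\rr^5$ of the origin satisfies $d\pi(Y_i)=X_i$, and it is a submersion by H\"ormander's condition.

Let $\Phi\in C_c^\infty(\pi^{-1}(Q\times\rr))$. The push-forward by $\pi$ of $\Phi$ times the Haar measure has a density $\phi\in C_c^\infty(Q\times\rr)$. Since both $Y_i$ and $X_i$ are divergence free, every smooth $f$ satisfies
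\[
\int_\GG(f\circ\pi)\,Y_i\Phi=-\int_\GG\big((X_if)\circ\pi\big)\Phi=-\int_{\rr^5}\phi\,X_if=\int_{\rr^5}f\,X_i\phi.
\]
The equality of the first and last terms extends by approximation to all $f\in L^1_{loc}(Q\times\rr)$. With $f=u$, it shows that $U=u\circ\pi$ satisfies $Y_iU=(X_iu)\circ\pi\in L^p_{loc}$. With $f=|Xu|^{p-2}X_iu$, after summing over $i$, it shows that $U$ is $p$-harmonic.

Near the identity $\pi$ is a coordinate projection in suitable charts. A $C^{0,\alpha}$ representative of $U$ would thus give one of $u$ near the origin, which does not exist.
\end{proof}

\begin{remark}
The exponent $p=2$ has to be excluded in Theorem \ref{th:counter}, by H\"ormander's theorem. Our results do not decide whether Theorem \ref{th:main} extends to steps three and four, nor whether $Du$ is continuous in step two when $\mu=0$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Cap97} L. Capogna. Regularity of quasi-linear equations in the Heisenberg group. \emph{Comm. Pure Appl. Math.}, 50:867--889, 1997.

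\bibitem{Cap99} L. Capogna. Regularity for quasilinear equations and $1$-quasiconformal maps in Carnot groups. \emph{Math. Ann.}, 313:263--295, 1999.

\bibitem{CCLO} L. Capogna, G. Citti, E. Le Donne, and A. Ottazzi. Conformality and $Q$-harmonicity in sub-Riemannian manifolds. \emph{J. Math. Pures Appl.}, 122:67--124, 2019.

\bibitem{CCZ} L. Capogna, G. Citti, and X. Zhong. Regularity theory of quasilinear elliptic and parabolic equations in the Heisenberg group. arXiv:2212.10605.

\bibitem{CDG} L. Capogna, D. Danielli, and N. Garofalo. An embedding theorem and the Harnack inequality for nonlinear subelliptic equations. \emph{Comm. Partial Differential Equations}, 18:1765--1794, 1993.

\bibitem{CHY} J.-H. Cheng, J.-F. Hwang, and P. Yang. Existence and uniqueness for $p$-area minimizers in the Heisenberg group. \emph{Math. Ann.}, 337:253--293, 2007.

\bibitem{CM} G. Citti and S. Mukherjee. Regularity of quasi-linear equations with H\"ormander vector fields of step two. \emph{Adv. Math.}, 408, 2022. arXiv:2110.04377.

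\bibitem{DS} L. Damascelli and B. Sciunzi. Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations. \emph{J. Differential Equations}, 206:483--515, 2004.

\bibitem{Dom} A. Domokos. Differentiability of solutions for the non-degenerate $p$-Laplacian in the Heisenberg group. \emph{J. Differential Equations}, 204:439--470, 2004.

\bibitem{GN} N. Garofalo and D.-M. Nhieu. Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces. \emph{Comm. Pure Appl. Math.}, 49:1081--1144, 1996.

\bibitem{GPPV} G. Giovannardi, A. Pinamonti, J. Pozuelo, and S. Verzellesi. The prescribed mean curvature equation for $t$-graphs in the sub-Finsler Heisenberg group $\hh^n$. \emph{Adv. Math.}, 451, 2024.

\bibitem{Giu} E. Giusti. \emph{Direct methods in the calculus of variations}. World Scientific, 2003.

\bibitem{Hor} L. H\"ormander. Hypoelliptic second order differential equations. \emph{Acta Math.}, 119:147--171, 1967.

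\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva. \emph{Linear and quasilinear elliptic equations}. Academic Press, 1968.

\bibitem{MM} J. J. Manfredi and G. Mingione. Regularity results for quasilinear elliptic equations in the Heisenberg group. \emph{Math. Ann.}, 339:485--544, 2007.

\bibitem{MZZ} G. Mingione, A. Zatorska-Goldstein, and X. Zhong. Gradient regularity for elliptic equations in the Heisenberg group. \emph{Adv. Math.}, 222:62--129, 2009.

\bibitem{Mos} J. Moser. A new proof of De Giorgi's theorem concerning the regularity problem for elliptic differential equations. \emph{Comm. Pure Appl. Math.}, 13:457--468, 1960.

\bibitem{MZ} S. Mukherjee and X. Zhong. $C^{1,\alpha}$-regularity for variational problems in the Heisenberg group. \emph{Anal. PDE}, 14:567--594, 2021.

\bibitem{Pal} R. S. Palais. A global formulation of the Lie theory of transformation groups. \emph{Mem. Amer. Math. Soc.}, 22, 1957.

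\bibitem{Ric} D. Ricciotti. On the $C^{1,\alpha}$ regularity of $p$-harmonic functions in the Heisenberg group. \emph{Proc. Amer. Math. Soc.}, 146:2937--2952, 2018.

\bibitem{Tol} P. Tolksdorf. Regularity for a more general class of quasilinear elliptic equations. \emph{J. Differential Equations}, 51:126--150, 1984.

\bibitem{Zho} X. Zhong. Regularity for variational problems in the Heisenberg group. arXiv:1711.03284.

\end{thebibliography}

\end{document}
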